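# Every topological Anosov or pseudo-Anosov flow on a closed 3-manifold has a smooth model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every topological Anosov flow on a closed 3-manifold is orbit equivalent to a $C^\infty$ Anosov flow. This was conjectured by Bonatti and Wilkinson and was known for transitive flows by work of Shannon. We also prove the corresponding statement for pseudo-Anosov flows, that is, for all expansive flows in dimension three. Following Cawley and Asaoka, we use measures on strong leaves as new coordinates. Without transitivity the expansion rate of these measures cannot be prescribed, so we find it by a fixed point argument.

## 1. Introduction

Throughout, $M$ is a closed connected smooth 3-manifold, not necessarily orientable, with a Riemannian distance $d$. Flows are continuous and have no fixed points. An *orbit equivalence* is a homeomorphism taking oriented orbits to oriented orbits.

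### The problem and previous results

A topological Anosov flow has the weak foliations and the topological dynamics of an Anosov flow, with no differentiability and no exponential rates. Such flows arise from surgery, from group actions on the plane, and from centre foliations of partially hyperbolic diffeomorphisms. Bonatti and Wilkinson [BW] conjectured that each is orbit equivalent to a smooth Anosov flow; see [Sh, Question 1.1].

Shannon [Sh] proved this for **transitive** flows. Agol and Tsang [AT, Theorem 5.11] extended his theorem to **transitive** pseudo-Anosov flows. This approach uses Birkhoff sections, which exist only for transitive flows. Both general questions are recorded as open by Barthelmé and Mann [BM, Remarks 1.1.8 and 1.1.11]. The Anosov question is again stated as open by Béguin and Iakovoglou [BI] in July 2026.

### Results

**Theorem A.** *Every topological Anosov flow on $M$ is orbit equivalent to a $C^\infty$ Anosov flow on $M$.*

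To state the singular version, let $\Pi_k$, $k\ge2$, be the flat cone made of $2k$ Euclidean quadrants glued cyclically. Away from the vertex it has flat coordinates $x,y$, defined up to sign. It carries a *stable* foliation $y=\text{const}$ and an *unstable* foliation $x=\text{const}$. The two leaves through the vertex are stars with $k$ prongs. For an isometry $\sigma$ of $\Pi_k$ preserving each foliation, and for $\kappa>0$, put
$$N(k,\sigma)=\Pi_k\times\mathbb R\,/\,(z,t+1)\sim(\sigma z,t),\qquad X_\kappa=\partial_t-\kappa x\,\partial_x+\kappa y\,\partial_y .$$
Rescaling the polar angle identifies $\Pi_k$ with $\mathbb R^2$. This makes $N(k,\sigma)$ a smooth manifold, and near the core circle the flat metric is comparable to a smooth one.

**Theorem B.** *Every topological pseudo-Anosov flow on $M$ is orbit equivalent to a flow $\psi$ on $M$ with the following properties, where $\Gamma$ is the union of the singular orbits.*

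1. *On $M\setminus\Gamma$, $\psi$ is generated by a nowhere vanishing $C^\infty$ vector field $Y$.*
2. *There is $\kappa>0$ such that each singular orbit has a neighbourhood diffeomorphic to a neighbourhood of the core of some $N(k,\sigma)$, by a map taking $Y$ to $X_\kappa$.*
3. *There are a continuous invariant splitting $T(M\setminus\Gamma)=E^s\oplus\mathbb RY\oplus E^u$ and constants $C,c>0$ such that $\|D\psi_t|E^s\|$ and $\|D\psi_{-t}|E^u\|$ are at most $Ce^{-ct}$ for $t\ge0$.*

*There is also such a model with a $C^1$ vector field in (1), for which the maps in (2) take the weak foliations to those of $N(k,\sigma)$.*

Definitions of "smooth pseudo-Anosov" vary, which is why both models are stated. We do not claim that the charts of the $C^\infty$ model also straighten the weak foliations. Theorem A is the case $\Gamma=\emptyset$.

Two consequences are immediate.

* Suppose a partially hyperbolic diffeomorphism of $M$ fixes every leaf of a centre foliation which is the orbit foliation of a topological Anosov flow. Then it is leaf conjugate to the time-one map of a $C^\infty$ Anosov flow.
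* The orientation preserving strong Markovian actions of [BI] all come from $C^\infty$ Anosov flows.

### Method

Cawley [Ca] and Asaoka [As] start from a smooth transitive Anosov system. They build measures on unstable leaves with prescribed Radon–Nikodym derivatives, and take their distribution functions as new coordinates. Asaoka then recovers a smooth flow by approximation and structural stability. Recent uses of this idea include [GS] and [FMP]. We use it to create a differentiable structure where none is given.

There are two obstacles. First, a continuous flow need not have strong foliations, and it has no evident class of Hölder functions. Section 2 supplies substitutes after a time change.

Second, Asaoka obtains a measure of full support by multiplying the potential by one constant to make its pressure zero. For a non-transitive flow there is a separate condition on each basic set. In Section 3 we instead require the potential in each box to be determined by the mass of that box. Large mass then causes strong damping, while zero mass causes almost no damping and hence exponential growth. The limit measure is therefore finite and has full support. No Markov partition or spectral decomposition is needed.

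### What we use about the flow

Let $D_k=\{|x|,|y|\le1\}\subset\Pi_k$. A *box* for a flow $\varphi$ is an embedded copy of $D_k\times[-r,r]$, of the form $(z,t)\mapsto\varphi_t(z)$, in which the weak stable and weak unstable plaques are the sets (leaf of $D_k$)$\,\times[-r,r]$. It is *regular* if $k=2$ and *singular* otherwise.

A topological pseudo-Anosov flow [BM, Definition 1.1.10] has weak stable and weak unstable singular foliations with the following properties.

* **(P1)** Every point is the centre of arbitrarily small boxes. The centres of singular boxes form a finite union $\Gamma$ of closed orbits.
* **(P2)** For every $\varepsilon>0$ there is $\delta>0$ with this property. If $p,q$ are joined by a path of diameter $<\delta$ in a weak stable leaf, then there is a homeomorphism $h$ of $[0,\infty)$ with $d(\varphi_tp,\varphi_{h(t)}q)\le\varepsilon$ for all $t\ge0$. The same holds for weak unstable leaves and the reversed flow.
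* **(P3)** (Expansivity.) For every $r>0$ there is $\varepsilon>0$ with this property. If $h$ is an increasing homeomorphism of $\mathbb R$ fixing $0$ and $d(\varphi_tp,\varphi_{h(t)}q)\le\varepsilon$ for all $t$, then $q=\varphi_up$ with $|u|\le r$.

The flow is topological Anosov when $\Gamma=\emptyset$. In fact topological pseudo-Anosov flows are exactly the expansive flows on $M$, by work of Inaba–Matsumoto, Oka and Paternain; see [BM, §1.1] and [Ia, Proposition 2.22, Theorem 2.23]. We use only (P1)–(P3), which are invariant under orbit equivalence.

We write $S_tg(p)=\int_0^tg(\varphi_sp)\,ds$.

## 2. A time change with strong foliations

Fix $r_0\in(0,1/4]$ smaller than every period. By compactness,
$$\inf\{d(\varphi_up,p):p\in M,\ \eta\le|u|\le r_0\}>0\qquad(0<\eta\le r_0).\tag{2.1}$$

An *$\varepsilon$-matching* of $(p,q)$ on an interval $I$ is a continuous strictly increasing map $h:I\to\mathbb R$ with $d(\varphi_tp,\varphi_{h(t)}q)\le\varepsilon$ on $I$. For small $\varepsilon$, every such $h$ satisfies
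$$|h(t')-h(t)-(t'-t)|\le\omega(\varepsilon)\quad\text{for }|t'-t|\le1,\tag{2.2}$$
where $\omega(\varepsilon)\to0$ as $\varepsilon\to0$. Indeed, the quantity $u$ inside the absolute value is continuous in $t'$ and vanishes at $t'=t$. The map $\varphi_u$ moves the point $\varphi_{h(t)+t'-t}q$ by $o(1)$, so (2.1) applies.

**Lemma 2.1.** *For $0<r\le r_0$ there is $\varepsilon>0$ such that for every $\eta>0$ there is $K$ with the following property. If $h$ is an $\varepsilon$-matching of $(p,q)$ on $[a-K,b+K]$, where $b=\infty$ is allowed, then $(p,q)$ has an $\eta$-matching $h'$ on $[a,b]$ with $|h'-h|\le r$.*

*Proof.* Take $\varepsilon$ so small that $\omega(\varepsilon)\le r/4$, and that affine interpolation at the integers turns any $\varepsilon$-matching into a matching within the constant that (P3) gives for $r/4$. The interpolated maps have slopes in $[1/2,3/2]$.

We claim that for each $\eta'>0$ there is $K$ such that any $\varepsilon$-matching on $[m-K,m+K]$, $m\in\mathbb Z$, satisfies $d(\varphi_mp,\varphi_{h(m)+u}q)\le\eta'$ for some $|u|\le r/4$. Otherwise take counterexamples with $K\to\infty$, normalised by $m=h(m)=0$. A limit of the points and of the interpolated matchings contradicts (P3).

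Use the claim to correct $h(m)$ to $h'(m)$ at each integer $m\in[a-1,b+1]$, and interpolate affinely. Then $|h'-h|\le r/4+2\omega(\varepsilon)\le r$. The numbers $h'(m+1)-h'(m)-1$ have modulus at most $r$, so by (2.1) they tend to $0$ uniformly with $\eta'$. Hence $h'$ is an $\eta$-matching when $\eta'$ is small. ∎

Call a continuous function $g$ on $M$ *tame* if for every $\eta>0$ there is $\varepsilon>0$ such that
$$\Big|\int_a^bg(\varphi_tp)\,dt-\int_{h(a)}^{h(b)}g(\varphi_tq)\,dt\Big|\le\eta$$
for every $\varepsilon$-matching on every interval $[a,b]$. This is a version of Walters' condition that allows reparametrisation. Tame functions form a vector space.

We use Frink's metrization lemma [Ke, Chapter 6, Lemma 12]. Suppose $W_n\subset D\times D$ are symmetric sets containing the diagonal, with $W_0=D\times D$ and $W_{n+1}\circ W_{n+1}\circ W_{n+1}\subset W_n$. Then $D$ has a pseudometric $\rho$ which is at most $2^{-n}$ on $W_n$ and vanishes only on $\bigcap W_n$. Its use for expansive homeomorphisms goes back to Reddy and Fathi; see [Fa].

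**Lemma 2.2.** *For every point $o$ and neighbourhood $V$ of $o$, there is a tame $g\ge0$ supported in $V$ with $g(o)>0$.*

*Proof.* Take a box $D\times[-4r,4r]\subset V$ centred at $o$, with $r\le r_0$. Take $\varepsilon$ from Lemma 2.1 for $r/2$. Decrease it so that $\omega(\varepsilon)\le r/4<1/10$, and so that
$$z,z'\in D,\quad|u|\le4r,\quad d(z,\varphi_uz')\le\varepsilon\quad\Longrightarrow\quad|u|\le r.\tag{2.3}$$
Let $K$ correspond to $\eta=\varepsilon/3$, and put $T_n=(3/2)^nT_0$ with $T_0$ large. For $n\ge1$, let $W_n$ consist of the pairs $(z,z')\in D\times D$ such that both $(z,z')$ and $(z',z)$ have an $\varepsilon/3$-matching $h$ on $[-T_n,T_n]$ with $|h(0)|\le r$.

Such matchings satisfy $|h(t)|\le1.1|t|+1$. Since $1.1^2<3/2$, the composition of three of them at level $n+1$ is defined on $[-T_n-K,T_n+K]$ when $T_0$ is large. It is an $\varepsilon$-matching, and its value at $0$ has modulus at most $3r+2\omega(\varepsilon)\le7r/2$. Lemma 2.1 and (2.3) now give $W_{n+1}\circ W_{n+1}\circ W_{n+1}\subset W_n$.

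Each $W_n$ is a neighbourhood of the diagonal, and their intersection is the diagonal by Lemma 2.1. So Frink's lemma gives a continuous metric $\rho$ on $D$. Choose an open neighbourhood $O$ of $o$ in $D$ with $\overline O\subset\operatorname{int}D$. Choose a continuous $\beta\ge0$ supported in $(-r,r)$ with $\beta(0)>0$. Put
$$\xi(z)=\rho(z,D\setminus O),\qquad g(\varphi_tz)=\beta(t)\xi(z),$$
and let $g=0$ outside the box.

To check tameness, let $h$ be an $\varepsilon'$-matching of $(p,q)$ on $[a,b]$, and let $o(1)$ refer to $\varepsilon'\to0$. Extend $h$ with slope one to $[a-1,b+1]$, where it is an $o(1)$-matching. Each visit $\varphi_tp=z\in O$ that contributes to the first integral corresponds to a visit $\varphi_sq=z'\in D$ with $s-h(t)=o(1)$ and $d(z,z')=o(1)$. The same holds with $p,q$ exchanged. Visits to $D$ are at least $8r$ apart, so this pairs off all contributing visits.

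At most two pairs have $t\notin[a+2r,b-2r]$. By (2.2), each contributes $o(1)$ to the difference of the integrals. Every other pair contributes at most $\rho(z,z')\int\beta$, which is also $o(1)$. Moreover, if $t$ is at distance at least $2T_n$ from $\{a,b\}$, then translates of $h$ and $h^{-1}$ show that $(z,z')\in W_n$. Only $O((3/2)^n)$ visits lie within $2T_{n+1}$ of $\{a,b\}$. So for every $N$ the difference is at most
$$C(3/2)^N\,o(1)+C\sum_{n\ge N}(3/4)^n .$$
Choose $N$ large and then $\varepsilon'$ small. ∎

By Lemma 2.2 there is a positive tame function $G$. Adding bumps at the singular orbits and rescaling, we may assume that $G$ has integral $1$ over each singular orbit. Reparametrise the flow so that the new time is $\int G\,dt$. Matchings of orbit segments do not depend on the parametrisation. We may therefore assume from now on that:

> The constant function $1$ is tame, and all singular orbits have period $1$.

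We choose $r_0$ again. Lemmas 2.1 and 2.2 apply to the new flow.

**Lemma 2.3.** *There is $\delta_0>0$ with the following property. On the set of pairs $(p,q)$ joined by a path of diameter $<\delta_0$ in a weak stable leaf, there is a continuous function $\theta^s$, with $|\theta^s|\le r_0/4$, such that*
$$d(\varphi_{t+\theta^s(p,q)}p,\ \varphi_tq)\to0\quad\text{uniformly as }t\to+\infty.\tag{2.4}$$
*For every tame $g$, the limit*
$$c_g(p,q)=\lim_{t\to+\infty}\big(S_{t+\theta^s(p,q)}g(p)-S_tg(q)\big)$$
*is uniform, and $c_g$ is bounded and continuous. Both $\theta^s$ and $c_g$ are additive, as in $c_g(p,q)+c_g(q,o)=c_g(p,o)$. For small $t$, we have $\theta^s(p,\varphi_tp)=t$ and $c_g(p,\varphi_tp)=S_tg(p)$.*

*Proof.* By (P2), $(q,p)$ has an $\varepsilon$-matching $h$ on $[0,\infty)$ with $h(0)=0$, where $\varepsilon$ is small if $\delta_0$ is. Since $1$ is tame, we may assume $|h(t)-t|\le r_0/8$ for all $t$. Lemma 2.1 gives $\eta$-matchings $h_\eta$ on $[K(\eta),\infty)$ with $|h_\eta(t)-t|\le r_0/4$.

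By tameness of $1$, the oscillation of $h_\eta(t)-t$ tends to $0$ with $\eta$. By (2.1), $h_\eta-h_{\eta'}\to0$ uniformly on the common domain as $\eta,\eta'\to0$. So there is a constant $\theta^s(p,q)$ with $\sup_t|h_\eta(t)-t-\theta^s(p,q)|\to0$, uniformly in $(p,q)$. This gives (2.4).

By (2.1), at most one number in $[-r_0/2,r_0/2]$ makes the distance in (2.4) tend to zero. This uniqueness gives additivity and the formula on orbits. It also gives continuity, because the uniform convergence in (2.4) passes to limits of pairs.

Finally, $t\mapsto t+\theta^s(p,q)$ is an $o(1)$-matching on $[T,\infty)$ as $T\to\infty$. So tameness of $g$ gives the uniform Cauchy criterion for $c_g$, and the remaining claims follow. ∎

In the same way we obtain $\theta^u$ on weak unstable leaves, with $t\to-\infty$ in (2.4). From now on all boxes have diameter $<\delta_0$.

A *u-arc* is a compact arc in a weak unstable leaf such that $\theta^u(p,q)=0$ whenever $p,q$ are close along the arc. These are the arcs of the strong unstable leaves. The flow takes u-arcs to u-arcs.

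A *u-box* is a box $D\times[-r,r]$ such that $\theta^u$ vanishes on pairs in each unstable leaf $\ell$ of $D$. The sets $\ell\times\{t\}$ are its *u-plaques*. A u-arc contained in a u-box lies in one u-plaque.

Every point is the centre of arbitrarily small u-boxes. To see this, start with any box, and let $z_*$ be the point where the unstable leaf of $z\in D$ meets the stable leaf of the centre. Replace $z$ by $\varphi_{\theta^u(z,z_*)}z$ and shrink the box.

For u-plaques $P,P'$ of a regular u-box, $H:P\to P'$ denotes the holonomy along weak stable plaques.

## 3. Radon–Nikodym realization without transitivity

**Theorem 3.1.** *For every sufficiently small $\kappa>0$ there is a tame function $f\ge\kappa$, equal to $\kappa$ near $\Gamma$, and a finite Borel measure $\mu$ on each u-arc in $M\setminus\Gamma$. These measures are compatible with restriction and satisfy:*

* *(a) $\mu$ has no atoms, is positive on nondegenerate arcs, and is uniformly bounded on arcs of small diameter;*
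* *(b) $d\mu(p)=e^{-c_f(p,Hp)}\,d\mu(Hp)$ for every holonomy $H$ in a regular u-box;*
* *(c) $d\mu(\varphi_tp)=e^{S_tf(p)}\,d\mu(p)$ for all $t$.*

### Preparations

Choose finitely many u-boxes $B_j$ and continuous functions $0\le\chi_j\le\chi_j^+\le1$ supported in $\operatorname{int}B_j$, with $\chi_j^+=1$ near $\operatorname{supp}\chi_j$. Choose them, and $\delta\in(0,\delta_0/3)$, so that each ball of radius $4\delta$ lies in some set $\{\chi_j=1\}$. Call a u-arc *short* if its diameter is at most $\delta$. A short u-arc extends, within a u-plaque, to a u-arc of diameter exactly $\delta$.

Uniform continuity and the unstable version of Lemma 2.3 give two facts.

* **(A1)** Given $T,\eta>0$, there is $N$ such that $\varphi_tJ$ is a union of at most $N$ u-arcs of diameter $\le\eta$ whenever $J$ is short and $|t|\le T$. The same holds for arcs in the u-plaques of any fixed u-box.
* **(A2)** As $t\to\infty$, $\operatorname{diam}\varphi_{-t}J\to0$ uniformly over u-arcs $J$ of diameter $<\delta_0$. For tame $g$, the oscillation of $S_tg$ on $\varphi_{-t}J$ is bounded independently of such $J$ and of $t\ge0$.

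A *field* $m$ assigns a finite Borel measure to each u-arc in $M$, compatibly with restriction. Put $\|m\|=\sup\{m(J):J\text{ short}\}$. If $y_j$ is the $y$-coordinate of $B_j$, define fields
$$\nu=\sum_j\chi_j\,|dy_j|,\qquad\nu^+=\sum_j\chi^+_j\,|dy_j|.$$
They have no atoms. Their norms are finite by (A1), since a sufficiently small u-arc meeting $\operatorname{supp}\chi_j^+$ lies in one u-plaque of $B_j$. For each $\eta>0$, the $\nu$-mass of u-arcs of diameter $\ge\eta$ has a positive lower bound.

There is $\lambda>0$ such that every nondegenerate u-arc $J$ satisfies
$$\nu(\varphi_tJ)\ge c_Je^{\lambda t}\qquad(t\ge0)\tag{3.1}$$
for some $c_J>0$. Indeed, by (A2), $\varphi_tJ$ has diameter $>3\delta$ for all large $t$. If $\operatorname{diam}J=\delta$, this holds for all $t\ge T_1$, with $T_1$ independent of $J$. An arc of diameter $>3\delta$ contains two non-overlapping arcs of diameter $\delta$. So we may take $\lambda=(\log2)/T_1$.

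Fix any $\kappa\in(0,\lambda/2)$.

Choose an open neighbourhood $U$ of $\Gamma$, empty if $\Gamma$ is empty, such that
$$\text{for every short }J,\ J\cap U\text{ lies in a subarc }J_0\text{ with }\varphi_1J_0\text{ short}.\tag{3.2}$$
This is possible because $J$ lies in a u-plaque of some $B_j$. A small $U$ misses the regular $B_j$, and meets the singular ones inside $\{|x|,|y|\le\eta\}$ with $\eta$ small. This last set meets each u-plaque in a connected set of small diameter, if at all.

By Lemma 2.2 we can choose, for $i=1,\dots,l$:

* regular u-boxes $Q_i$;
* compact sets $K_i\subset\operatorname{int}Q_i$ that cover $M\setminus U$;
* tame functions $g_i\ge0$, supported in $\operatorname{int}Q_i$, with $S_1g_i\ge1$ on $K_i$.

For $a\in[0,\infty)^l$, define a potential and a one-parameter group of operators on fields by
$$f_a=\kappa+\sum_ia_ig_i,\qquad d(L_tm)(p)=e^{-S_tf_a(p)}\,dm(\varphi_tp).$$
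For integers $k$, put
$$\nu_k=\int_k^{k+1}L_t\nu\,dt=L_k\nu_0,\qquad b_k=\|\nu_k\|,\qquad b_{k,i}=\sup_{J\text{ short}}\nu_k(J\cap K_i).$$
All these objects depend on $a$.

### Step 1. Choice of the potential

Fix $n\ge1$. The map $a\mapsto\big(\frac1n\sum_{k=0}^{n-1}b_{k,i}(a)\big)_i$ is continuous. Indeed, changing $a$ to $a'$ multiplies all weights by factors between $e^{-Cn|a-a'|}$ and $e^{Cn|a-a'|}$. Each coordinate of the map is bounded by its value at $a=0$. By Brouwer's theorem there is $a=a^{(n)}$ with
$$a_i=\frac1n\sum_{k=0}^{n-1}b_{k,i}(a)\qquad(i=1,\dots,l).\tag{3.3}$$
From now on $L_t$, $\nu_k$, $b_k$ and $b_{k,i}$ refer to $a^{(n)}$. Put
$$f_n=f_{a^{(n)}},\qquad\mu_n=\frac1n\sum_{k=0}^{n-1}\nu_k,\qquad Z_n=\frac1n\sum_{k=0}^{n-1}b_k\ \ge\|\mu_n\|.$$
Constants denoted by $C$ do not depend on $n$.

### Step 2. The sequences $a^{(n)}$ and $Z_n$ are bounded

We have $\nu_{k+1}=L_1\nu_k$. Also $S_1f_n\ge\kappa$ everywhere, and $S_1f_n\ge a_i$ on $K_i$. So (3.2) and (A1) give
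$$b_{k+1}\le e^{-\kappa}b_k+\sum_ib_{k+1,i},\qquad b_{k+1,i}\le Ne^{-a_i}b_k .$$
Furthermore $b_0\le C_0$, independently of $a$. Averaging over $k$ and using (3.3), we get
$$(1-e^{-\kappa})Z_n\le C_0+\sum_ia_i,\qquad a_i\le C_0+Ne^{-a_i}Z_n .$$
Thus $\alpha=\max_ia_i$ satisfies $\alpha\le C_0+Ce^{-\alpha}(1+\alpha)$. This bounds $\alpha$, and hence $Z_n$.

In particular, the estimates of Lemma 2.3 and (A2) hold uniformly for the functions $f_n$. Also, for each fixed $k\in\mathbb Z$, $b_k$ is bounded independently of $n$.

### Step 3. The last terms of the average are bounded

We claim that every field $m$ satisfies
$$\|L_km\|\le C\,\|m\|\,b_k\qquad(k\ge0).\tag{3.4}$$
Let $J$ be short. Cut $\varphi_kJ$ into consecutive arcs of diameter $\delta$ and one last short arc. Extend the last one to a u-arc $I'$ of diameter $\delta$. Each resulting arc $I$ satisfies $m(I)\le\|m\|$ and $\nu_0(I)\ge1/C$. By (A2), the weight $e^{-S_kf_n}$ varies by a bounded factor on $\varphi_{-k}I$. Hence
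$$L_km(\varphi_{-k}I)\le C\|m\|\,\nu_k(\varphi_{-k}I).$$
Since $\nu_k$ has no atoms, summing gives
$$L_km(J)\le C\|m\|\big(\nu_k(J)+\nu_k(\varphi_{-k}I')\big).$$
By (A1) and (A2), $\varphi_{-k}I'$ is a union of boundedly many short arcs. This proves (3.4).

Taking $m=\nu_{n-1-k}$ gives $b_{n-1}\le Cb_kb_{n-1-k}$. Therefore $\sqrt{b_{n-1}}\le C(b_k+b_{n-1-k})$. Averaging over $0\le k<n$ gives $\sqrt{b_{n-1}}\le CZ_n$. By Step 2 and one more use of (3.4),
$$b_{n-1}+b_n\le C.\tag{3.5}$$

### Step 4. Holonomy

Fix a regular u-box. We show that, as $n\to\infty$, uniformly over its u-plaques $P,P'$,
$$\big\|\mu_n|_P-e^{-c_{f_n}(\cdot,H\cdot)}H^*(\mu_n|_{P'})\big\|_{TV}\to0,\tag{3.6}$$
$$\frac1n\sum_{k=0}^{n-1}\sup_P\nu_k(P)\le C\mu_n(P')+o(1).\tag{3.7}$$
Here $\|\cdot\|_{TV}$ is the total variation norm.

For $p\in P$ write
$$\theta(p)=\theta^s(p,Hp),\qquad p_t=\varphi_{t+\theta(p)}p,\qquad q_t=\varphi_tHp .$$
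On $P\times\mathbb R$ consider the measure $d(L_t\nu)(p)\,dt$. Let $\tilde\nu_k$ be the projection to $P$ of its restriction to $\{k\le t-\theta(p)<k+1\}$.

The points $p_t$ and $q_t$ are joined in their weak stable leaf by a path whose diameter tends to $0$ uniformly as $t\to\infty$. To obtain it, let $o$ run from $p$ to $Hp$ in their weak stable plaque, and take the points $\varphi_{t+\theta^s(o,Hp)}o$.

So for large $t$, if one of $p_t,q_t$ is near $\operatorname{supp}\chi_j$, then both lie in one weak stable plaque of $B_j$, at points where $\chi_j^+=1$. Locally in $(p,t)$, we then have $y_j(p_t)=y_j(q_t)=F(p)$ for a function $F$ independent of $t$. (In a singular box, use $|y_j|$.) The shear $(p,t)\mapsto(p,t+\theta(p))$ preserves $|dF|\,dt$.

Consequently, for large $k$, the $j$-th summands of $\tilde\nu_k$ and of $e^{-c_{f_n}}H^*\nu_k$ are integrals over $k\le t<k+1$ against the same measure $|d(y_j\circ\varphi_t\circ H)|\,dt$. The respective integrands are
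$$e^{-S_{t+\theta(p)}f_n(p)}\chi_j(p_t)\qquad\text{and}\qquad e^{-c_{f_n}(p,Hp)-S_tf_n(Hp)}\chi_j(q_t).$$
By Lemma 2.3 and uniform continuity of $\chi_j$, these differ by at most $o(1)\,e^{-S_tf_n(Hp)}\chi_j^+(q_t)$ as $t\to\infty$, uniformly in $n$. Applying (3.4) to the field $\int_0^1L_t\nu^+dt$, we obtain
$$\big\|\tilde\nu_k-e^{-c_{f_n}}H^*\nu_k\big\|_{TV}\le\varepsilon_k(1+b_k)\qquad(k\ge-1).\tag{3.8}$$
Here $\varepsilon_k\to0$, and $\varepsilon_k$ is independent of $n,P,P'$. For the finitely many small $k$, we just use that both measures have bounded mass.

By Step 2 and (3.5),
$$\frac1n\sum_{k=-1}^n\varepsilon_k(1+b_k)\to0 .$$
Since $|\theta|\le1$, the measures $\sum_{k=0}^{n-1}\tilde\nu_k$ and $n\mu_n|_P$ differ by at most $\nu_{-1}+\nu_0+\nu_{n-1}+\nu_n$. This has bounded mass by (3.5). So summing (3.8) proves (3.6).

Also $\nu_k\le\tilde\nu_{k-1}+\tilde\nu_k+\tilde\nu_{k+1}$ on $P$. Apply (3.8) to the right side, take the supremum over $P$, and average over $k$. With (3.5), this proves (3.7).

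### Step 5. The limit

Choose countably many regular u-boxes whose interiors cover $M\setminus\Gamma$. Pass to a subsequence along which $a^{(n)}\to a$ and $\mu_n$ converges weakly on one u-plaque of each box. By (3.6), it then converges on all their u-plaques.

The limits on open plaques agree on overlaps. They define a locally finite measure $\mu$ on each strong unstable leaf of $M\setminus\Gamma$. For every u-arc $J\subset M\setminus\Gamma$,
$$\limsup\mu_n(J)\le\mu(J),\qquad\mu(\operatorname{int}J)\le\liminf\mu_n(J).\tag{3.9}$$

Put $f=f_a$. It is tame, at least $\kappa$, and equal to $\kappa$ near $\Gamma$. By (3.6), property (b) holds on the interiors of plaques. Taking $H=\varphi_t$ for small $t$ and composing gives (c).

By Step 2 and (3.9), $\mu(\operatorname{int}J)\le C$ for all short $J\subset M\setminus\Gamma$. Hence
$$e^{\kappa t}\mu(\{p\})\le\mu(\{\varphi_tp\})\le C\qquad(t\ge0).$$
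So $\mu$ has no atoms. Only positivity remains to be proved.

### Step 6. Full support

Suppose $\mu(J)=0$ for a nondegenerate u-arc $J\subset M\setminus\Gamma$. Choose a nondegenerate arc $J'\subset\operatorname{int}J$. Let $\mathcal I$ be the set of $i$ such that $\varphi_tJ'$ meets $Q_i$ for arbitrarily large $t$.

Let $i\in\mathcal I$, and let $P'$ be a u-plaque of $Q_i$ meeting $\varphi_tJ'$. If $t$ is large, then $\varphi_{-t}P'$ is a very small u-arc meeting $J'$, by (A2). So it lies in $J$, and $\mu(P')=0$ by (c). By (3.9), $\mu_n(P')\to0$.

By (A1), the intersection of a short arc with $K_i$ is covered by boundedly many u-plaques of $Q_i$. Thus (3.3) and (3.7) give
$$a_i^{(n)}\le\frac Cn\sum_{k=0}^{n-1}\sup_{P\subset Q_i}\nu_k(P)\longrightarrow0\qquad(i\in\mathcal I).$$

There is $t_0$ such that, for $t\ge t_0$, the arc $\varphi_tJ'$ meets only those $Q_i$ with $i\in\mathcal I$. Hence, for all large $n$, we have $f_n\le2\kappa$ on $\bigcup_{t\ge t_0}\varphi_tJ'$. By (3.1), for some $c>0$,
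$$\mu_n(J')\ge\frac cn\int_{t_0}^ne^{(\lambda-2\kappa)t}\,dt\longrightarrow\infty .$$
This contradicts Step 2 and proves Theorem 3.1. ∎

## 4. The $C^1$ model

Apply Theorem 3.1 to $\varphi$ and to the reversed flow, with the same $\kappa$. We obtain measures $\mu^u,\mu^s$ on the strong unstable and strong stable leaves, and functions $f^u,f^s\ge\kappa$, with
$$d\mu^u(\varphi_tp)=e^{S_tf^u(p)}d\mu^u(p),\qquad d\mu^s(\varphi_tp)=e^{-S_tf^s(p)}d\mu^s(p).\tag{4.1}$$
Singular boxes will be taken inside the region where $f^u=f^s=\kappa$.

### Transverse coordinates

Take a u-box centred at a point $o$. Let $\pi$ be its projection along weak stable plaques onto the u-plaque through $o$. Let $y_o(p)$ be the $\mu^u$-measure of the open arc from $o$ to $\pi(p)$, taken with a sign if $o\notin\Gamma$. By Theorem 3.1(a), this is finite, and it is a topological coordinate on each prong at $o$. On each u-plaque, away from $\Gamma$,
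$$d\mu^u=e^{w_o}|dy_o|,\qquad w_o(p)=-c_{f^u}(p,\pi p).\tag{4.2}$$
The function $w_o$ is continuous and bounded.

In a regular box, (4.2) is Theorem 3.1(b). In a singular box it follows, near any point with $\pi p\ne o$, by using a chain of regular u-boxes from $p$ to $\pi p$ and the additivity of $c_{f^u}$. Each u-plaque has only one remaining point, and that point has measure zero.

Define $x_o$ in the same way from $\mu^s$. Quadrant by quadrant, $z_o=(x_o,y_o)$ identifies the local orbit space at $o$ with a neighbourhood of the vertex of $\Pi_k$. The changes between these charts are as follows.

* Near a point of $M\setminus\Gamma$, they have the form $(x,y)\mapsto(x'(x),y'(y))$. By (4.2), $|dy'/dy|=e^{w_o-w_{o'}}$ along a u-arc. This is continuous and positive, and the same holds for $|dx'/dx|$. So the change is a $C^1$ diffeomorphism.
* For nearby singular points $o$ and $o'=\varphi_to$, (4.1) gives $z_{o'}=\sigma A^tz_o$. Here $A^t(x,y)=(e^{-\kappa t}x,e^{\kappa t}y)$, and $\sigma$ is an isometry preserving each foliation.

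### The time coordinate

Choose finitely many boxes $D_i\times[-r_i,r_i]$, each inside the domain of the chart $z_o$ of its centre. On them choose nonnegative functions $G_i(\varphi_tz)=\beta_i(t)\xi_i(z)$, extended by zero, such that:

* $\beta_i$ is continuous and supported in $(-r_i,r_i)$;
* $\xi_i$ is supported in $\operatorname{int}D_i$, is $C^1$ in the new coordinates, and is constant near the vertex if the box is singular;
* $G=\sum G_i$ is positive on $M$ and has integral $1$ over each singular orbit.

Near each point, choose a primitive $T_i$ of $G_i$ along the flow. Take $\xi_i(z)\int_{-r_i}^t\beta_i$ if the point is interior to the $i$-th box, and take $0$ otherwise. Two such primitives differ locally by a constant multiple of $\xi_i(z)$. Hence two of the resulting functions $T=\sum T_i$ differ locally by a $C^1$ function of the transverse coordinates. Near $\Gamma$ that function is constant.

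Each $T$ increases strictly along orbits. So the maps $(z_o,T)$ are charts, and they form a $C^1$ atlas on $M\setminus\Gamma$. Let $\varphi'$ be the reparametrisation of $\varphi$ by the time $\int G\,dt$. In these charts $\varphi'$ is translation in $T$, so it is a $C^1$ flow on $M\setminus\Gamma$.

Along a singular orbit the chart changes are $(z,T)\mapsto(\sigma A^tz,T+\text{const})$. The orbit has period $1$ for both $\varphi$ and $\varphi'$. So a neighbourhood of it is identified with a neighbourhood of the core of
$$\Pi_k\times\mathbb R\,/\,(z,T+1)\sim(\sigma A^1z,T).$$
The map $(z,T)\mapsto(A^Tz,T)$ carries this to $N(k,\sigma)$. It takes $\partial_T$ to $X_\kappa$, and it takes the weak foliations to the model foliations.

### Transverse hyperbolicity

On $M\setminus\Gamma$, the quotient of the tangent bundle by the flow direction is the sum of two invariant line bundles, spanned by $\partial_x$ and $\partial_y$. By (4.2), $e^{w_o}|dy_o|$ is a continuous norm on the second, independent of the chart. The measure $\mu^s$ gives such a norm on the first.

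By (4.1), an orbit segment of $\varphi$-duration $t\ge0$ expands the second bundle by at least $e^{\kappa t}$ and contracts the first by at least the same factor. The times of $\varphi$ and $\varphi'$ are comparable. Near $\Gamma$ the norms are uniformly comparable to the flat ones, since finitely many charts suffice and the functions $w_o$ are bounded. So the *linear Poincaré flow* of $\varphi'$, meaning its action on this quotient bundle, is uniformly hyperbolic.

### A $C^1$ generator

By Whitney's smoothing theorem in its relative form [Hi, Chapter 2], $M\setminus\Gamma$ has a $C^\infty$ structure that is compatible with our $C^1$ atlas and agrees with the model near $\Gamma$. Together with the model charts, it gives a smooth closed manifold $M'$ homeomorphic to $M$. Homeomorphic smooth 3-manifolds are diffeomorphic (Moise, Munkres, Whitehead; see [Mu]). So we may identify $M'$ with $M$.

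We now use an averaging argument, which gives a relative form of Hart's theorem [Ha]. Embed $M$ smoothly in a Euclidean space, with a smooth neighbourhood retraction $\operatorname{ret}$. Let $\chi:M\to[0,1]$ be smooth, equal to $0$ near $\Gamma$, and equal to $1$ outside a compact subset of the open model neighbourhoods. Put
$$F_\varepsilon(p)=\operatorname{ret}\Big(\int_0^1\varphi'_{s\varepsilon\chi(p)}(p)\,ds\Big).$$
This map is the identity near $\Gamma$, and it tends to the identity in $C^1$ as $\varepsilon\to0$. So it is a $C^1$ diffeomorphism for small $\varepsilon$.

Consider the derivative of the integral along $\varphi'$. It is smooth near $\operatorname{supp}(1-\chi)\setminus\Gamma$, where the flow is smooth. Outside $\operatorname{supp}(1-\chi)$ it equals $(\varphi'_\varepsilon(p)-p)/\varepsilon$, which is $C^1$. Therefore $F_\varepsilon\varphi'_tF_\varepsilon^{-1}$ is generated by a $C^1$ vector field $X$ on $M\setminus\Gamma$. Near $\Gamma$ nothing has changed, and the linear Poincaré flow of $X$ is uniformly hyperbolic.

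### The splitting

Property (3) now follows by a standard argument; compare [Do]. Choose a smooth plane field $\mathcal N$ on $M\setminus\Gamma$ that is transverse to $X$ and equals $\ker dt$ near $\Gamma$. Let $\mathcal A_t$ be the linear Poincaré flow on $\mathcal N=\mathcal N^s\oplus\mathcal N^u$. The derivative of the time-one map sends $v\in\mathcal N$ to $\mathcal A_1v+\gamma(v)X$, where $\gamma$ is a bounded continuous linear form. Then
$$E^s=\Big\{v-\sum_{j\ge0}\gamma(\mathcal A_jv)\,X:\ v\in\mathcal N^s\Big\}$$
is a continuous, uniformly contracted line bundle. It consists exactly of the vectors that tend to zero in forward time, so it is invariant under the flow. Define $E^u$ symmetrically.

This proves the $C^1$ statement in Theorem B.

## 5. The $C^\infty$ model

Let $U$ be a small neighbourhood of $\Gamma$ whose closure lies in the open region where $X=X_\kappa$. Approximate $X$ in $C^1$ by a $C^\infty$ field $Y$ on $M\setminus\Gamma$ with $Y=X$ on $U$.

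If $\Gamma=\emptyset$, Anosov's structural stability theorem [An] says that $Y$ is Anosov and orbit equivalent to $X$. This proves Theorem A. In general we need the following relative version, whose proof adapts Moser's argument [Mo].

**Lemma 5.1.** *If $Y=X$ on $U$ and $Y$ is sufficiently $C^1$-close to $X$, then $Y$ satisfies (3) and its flow is orbit equivalent to that of $X$.*

*Proof.* Write $\varphi$ and $\psi$ for the flows of $X$ and $Y$. For bounded times they coincide near $\Gamma$, and they are uniformly $C^1$-close on the remaining compact set. So invariant cone fields for $\mathcal A_t$ persist, and the linear Poincaré flow of $Y$ is uniformly hyperbolic. Property (3) follows as above.

Use a Riemannian metric on $M\setminus\Gamma$ that is the flat metric near $\Gamma$. Put $\varrho(p)=\min(1,\operatorname{dist}(p,\Gamma))$. Let $U'=\{|x|,|y|<c\}$ be a much smaller neighbourhood of $\Gamma$ than $U$.

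Fix a small $\varepsilon_1>0$. For $v\in\mathcal N_p$ with $|v|\le\varepsilon_1\varrho(p)$ and for $|t|\le2$, define $\mathcal P_tv\in\mathcal N_{\varphi_tp}$ and a time $\tau$ near $t$ by
$$\psi_\tau(\exp_pv)=\exp_{\varphi_tp}(\mathcal P_tv).$$
Over a neighbourhood of $\overline{U'}$, we have $\mathcal P_t=\mathcal A_t$ and $\tau=t$ exactly. This is because the segment from $p$ to $p+v$ avoids $\Gamma$ and the flow is affine there. Over the compact set $M\setminus U'$, the implicit function theorem applies uniformly. It gives $\partial\tau/\partial t\in[1/2,2]$.

Put $R=\mathcal P_1-\mathcal A_1$, extended by zero to all vectors over $U'$. If $\eta$ is small and $Y$ is close to $X$, then $R$ is defined on $\{|v|\le\eta\}$ and has arbitrarily small Lipschitz constant on the fibres. Moreover $\sup|R(0)|\to0$ as $Y\to X$.

By hyperbolicity, the operator $V\mapsto V-(\mathcal A_1V)\circ\varphi_{-1}$ is invertible on the bounded continuous sections of $\mathcal N$. The contraction principle therefore gives a unique section $V$ with $\|V\|\le\eta$ and
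$$V(\varphi_1p)=\mathcal A_1V(p)+R(V(p)).\tag{5.1}$$
It satisfies $\|V\|\to0$ as $Y\to X$.

We claim that
$$|V(p)|\le C\|V\|\,\varrho(p).\tag{5.2}$$
This is clear outside $U'$. If $p\in U'$ has coordinates $(x,y)$, its forward orbit stays in $U'$ as long as $e^{\kappa t}|y|<c$. During that time (5.1) is linear, so each step multiplies the $y$-component of $V$ by $e^\kappa$. Hence the $y$-component of $V(p)$ is at most $C|y|\,\|V\|$. The backward orbit bounds the $x$-component by $C|x|\,\|V\|$. This proves (5.2).

So for $Y$ close to $X$, the section $V$ lies well inside the original domain of $\mathcal P_t$, and (5.1) reads $V\circ\varphi_1=\mathcal P_1V$. For $|t|\le1$, the section $\mathcal P_{-t}(V\circ\varphi_t)$ is another solution of norm at most $\eta$. By uniqueness it equals $V$.

Define $h(p)=\exp_pV(p)$ off $\Gamma$, and $h(p)=p$ on $\Gamma$. By (5.2), $h$ is continuous and close to the identity. It satisfies
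$$h(\varphi_tp)=\psi_{\tau_p(t)}h(p),\qquad\tau_p(0)=0,\qquad1/2\le\tau_p'\le2 .$$

There is $r>0$ such that no $Y$ near $X$ has a closed orbit of period $\le2r$. Suppose $h(p)=h(q)$. Then $\tau_q^{-1}\circ\tau_p$ is a $C\|V\|$-matching of $(p,q)$ on $\mathbb R$. If $Y$ is close enough to $X$, (P3) gives $q=\varphi_up$ with $|u|\le r$. Then $\psi_{\tau_p(u)}$ fixes $h(p)$ and $|\tau_p(u)|\le2r$, so $u=0$.

Thus $h$ is injective. By invariance of domain it is a homeomorphism of $M$, and it is the required orbit equivalence. ∎

The field $Y$ satisfies (1)–(3). This completes the proofs of Theorems A and B.
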